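\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\1}{\mathbf{1}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\newtheorem*{OP}{Open Problems}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the farthest peaks of stochastic heat equations with a
Fisher--KPP reaction: three Tracy--Widom laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $\partial_tu=\frac12\partial_x^2u+f(u)+\sigma(u)\dot W$ on the line,
with space-time white noise and an exponentially decaying initial function.
The reaction $f$ is of Fisher--KPP type with $f'(0)=r$, and $\sigma$ is
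Lipschitz with $\sigma(z)\ge\lambda z$, where $\lambda=\sigma'(0)>0$.
We locate the farthest peak of the solution itself, as opposed to that of its
moments. The solution dies out when $r<\lambda^4/24$. When $r>\lambda^4/24$,
the rightmost point at which it reaches a given level has an explicit speed and
fluctuations of order $t^{1/3}$. The limit law is the Tracy--Widom GSE, GUE or
GOE law, according as the decay rate of the initial function is larger than,
equal to, or smaller than $(2r-\lambda^4/12)^{1/2}$. This confirms the
predicted KPZ scaling of pulled fronts with multiplicative noise. For compactly
supported data, the limit law differs from that of the linearized equation.
\end{abstract}

\section{Introduction}

This paper concerns the invasion front of the stochastic heat equation
\begin{equation}\label{heat}
 \partial_tu_t(x)=\tfrac12\partial_x^2u_t(x)+f(u_t(x))+\sigma(u_t(x))\dot W(t,x)
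 \qquad(t>0,\ x\in\R).
\end{equation}
Here: (i) $\dot W$ is space-time white noise; (ii) $\sigma:\R_+\to\R$ is
Lipschitz and $\sigma(0)=0$; (iii) $f:\R_+\to\R$ is locally Lipschitz, bounded
above, and of at most polynomial growth, and $f(0)=0$; and (iv) $u_0$ is
positive on a set of positive measure and belongs to the class $\mathcal D$ of
measurable $\phi:\R\to\R_+$ with $\sup_x\e^{\rho|x|}\phi(x)<\infty$ for some
$\rho>0$.

Equation \eqref{heat} has a unique nonnegative mild solution. It is continuous
for $t>0$, stays in $\mathcal D$, and is monotone in $u_0$ and in $f$. For
Lipschitz $f$ these facts are classical \cite{Mueller,Shiga,Walsh}. The general
case follows by truncation: all the truncated solutions lie below a solution
with linear drift, and that solution is a.s.\ bounded on $[0,T]\times\R$.

When $f=0$, Conus and Khoshnevisan \cite{CK} asked how far from the origin one
can find high peaks. They showed that if
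${\rm L}_\sigma:=\inf_z|\sigma(z)/z|>0$, then the region in which the moments
of $u_t$ grow exponentially expands at a linear rate. Chen and Dalang \cite{CD}
sharpened their bounds. For linear $\sigma$ the exact rate was found in
\cite{CD} for the second moment, and by Huang, L\^e and Nualart \cite{HLN} for
all integer moments.

Those moments are carried by rare events, and a typical solution with $f=0$
dies out \cite{CCKK}. Peaks persist in a typical realization only if there is a
growth term. One can then ask the question of \cite{CK} about the solution
itself. Fix a level $\theta>0$, and define the \emph{position of the farthest
peak} by
\[
 R_t:=\sup\{x\in\R:\ u_t(x)\ge\theta\}\qquad(\sup\varnothing:=-\infty).
\]
We assume throughout that there are $r,\lambda,\beta>0$ such that
\begin{equation}\label{KPP}
\begin{gathered}
 f(z)\le rz\quad\text{and}\quad\sigma(z)\ge\lambda z\qquad\text{for all }z\ge0,\\
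 |f(z)-rz|+|\sigma(z)-\lambda z|=O(z^{1+\beta})\qquad\text{as }z\downarrow0.
\end{gathered}
\end{equation}
For $f$ this is the KPP condition. For $\sigma$ it says that the infimum
${\rm L}_\sigma=\lambda$ is attained at the origin. The basic example is
$f(z)=rz(1-z)$ and $\sigma(z)=\lambda z$, which is the Fisher--KPP equation
with a randomly perturbed growth rate.

Without noise, the behavior of $R_t$ is given by Bramson's theory
\cite{Bramson}. Put $v=\sqrt{2r}$. Up to bounded terms,
$R_t=vt-\frac3{2v}\ln t$ for steep initial data, $R_t=vt-\frac1{2v}\ln t$ when
$u_0(x)\asymp\e^{-vx}$, and $R_t$ is linear in $t$ when the decay rate is
smaller than $v$. Rocco, Ebert and van Saarloos \cite{RES} observed that
multiplicative noise makes such a front wander subdiffusively. Tripathy, Rocco,
Casademunt and van Saarloos \cite{TRCS} then predicted that its fluctuations
obey KPZ scaling, which here means that they have order $t^{1/3}$. We are not
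aware of a proof of that prediction, or of an earlier identification of the
limit law. Related rigorous work treats Wright--Fisher noise \cite{MMQ}, random
media that do not depend on time \cite{DS}, and equation \eqref{heat} on a
circle \cite{KKM,KKMS}.

Let $q$ be the solution of $q''=sq+2q^3$ with $q\sim{\rm Ai}$ at $+\infty$, and
let $\chi_2,\chi_1,\chi_4$ have the Tracy--Widom GUE, GOE and GSE distribution
functions
\begin{gather*}
 F_2(s)=\exp\Big(-\int_s^\infty(x-s)q(x)^2\,\d x\Big),\\
 F_1(s)=\sqrt{F_2(s)}\,\exp\Big(-\frac12\int_s^\infty q\Big),\qquad
 F_4(s)=\sqrt{F_2(s)}\,\cosh\Big(\frac12\int_s^\infty q\Big).
\end{gather*}
This is the normalization of Baik and Rains \cite{BR}.

\begin{theorem}\label{th:main}
If $r<\lambda^4/24$, then $\sup_xu_t(x)\to0$ in probability as $t\to\infty$.
If $r>\lambda^4/24$, put
\[
 v:=\sqrt{2r-\lambda^4/12}\qquad\text{and}\qquad b_t:=(\lambda^4t/2)^{1/3}.
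\]
Then the following limits hold in law as $t\to\infty$, for every $\theta>0$.
\begin{enumerate}
\item[\rm(i)] If $u_0(x)=O(\e^{-\mu x})$ as $x\to\infty$ for some $\mu>v$, in
particular if $u_0$ has compact support, then
\[
 \frac{v(R_t-vt)}{b_t}\Rightarrow\chi_4.
\]
\item[\rm(ii)] If $u_0(x)\asymp\e^{-vx}$ as $x\to\infty$, then
\[
 \frac{v(R_t-vt)}{b_t}\Rightarrow\chi_2.
\]
\item[\rm(iii)] If $u_0(x)\asymp\e^{-\mu x}$ as $x\to\infty$ for some
$\mu\in(0,v)$, then
\[
 \frac{\mu(R_t-ct)}{b_t}\Rightarrow2^{-2/3}\chi_1,
 \qquad\text{where }c:=\frac\mu2+\frac{v^2}{2\mu}.
\]
\end{enumerate}
\end{theorem}

Thus each of Bramson's three regimes selects a different random-matrix symmetry
class. The limits depend on $f$ and $\sigma$ only through $r$ and $\lambda$.

\begin{remark}
Linearizing \eqref{heat} at zero gives the right speed in case (i), but the
wrong law. By \cite{ACQ}, the logarithm of the fundamental solution of the
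linearized equation at $x=vt+y$ behaves like $-vy+b_t\chi_2$ when
$y=O(t^{1/3})$. Since $\E\chi_4\approx-3.26$ and $\E\chi_2\approx-1.77$, the
nonlinear front trails the linear one by a distance of order $t^{1/3}$. In a
homogeneous medium, and in the static random media of \cite{DS}, that delay is
at most logarithmic.
\end{remark}

The reason is as follows. Ahead of the front, $\e^{v(x-vt)}u_t(x)$ evolves like
the partition function of a directed polymer. Behind the front it is
negligible, because $u$ saturates. The front therefore acts as an absorbing
wall. The position of the wall is uncertain by $t^{1/3}$, but a polymer, whose
transversal scale is $t^{2/3}$, does not notice this. Cases (i) and (ii) are
thus governed by a polymer on a \emph{half line}, with one end at the wall and
the other end respectively at the wall or free. In case (iii) the relevant
paths reach the front from ahead and do not feel the wall.

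The use of a moving wall comes from the deterministic theory
\cite{Bramson,HNRR}. Our way of moving the endpoints of a polymer is close to
the slow decorrelation argument of \cite{CFP}. The limit laws for the linear
equation are known, and are recalled in Theorem \ref{th:exact}. What is new
here is the reduction of the nonlinear front to them.

Two questions remain beyond the present method.

\begin{OP}
\begin{enumerate}
\item What happens when $\sigma(z)<\lambda z$ away from zero, for instance when
$\sigma(z)=\lambda z(1-z)$? Is there a transition to Gaussian fluctuations as
$\lambda$ increases?
\item How does the solution behave when $r=\lambda^4/24$?
\end{enumerate}
\end{OP}

We now fix notation and state the results that we borrow. The field
$u_{t/\lambda^4}(x/\lambda^2)$ solves \eqref{heat} with coefficients
$f/\lambda^4$ and $\sigma/\lambda$. So \emph{from now on $\lambda=1$}. In cases
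(i) and (ii) we set $\gamma:=c:=v$, and in case (iii) we set $\gamma:=\mu$. In
all cases $\gamma c=(\gamma^2+v^2)/2$. We write $\chi$ for the limit variable
of the case at hand.

The heat kernel of variance $t$ is $p_t$, its semigroup is $P_t$, and
$\|\cdot\|_\nu$ is the norm of $L^\nu(\P)$. The noise is extended to negative
times, and its filtration is $(\mathcal F_t)$. The letters $C$ and $\kappa$
denote large and small positive constants that may change from line to line.
``W.h.p.'' means with probability tending to one, and a \emph{copy} of a random
object is one with the same law.

\begin{theorem}[The Green function \cite{AJRS,AKQ1}]\label{th:green}
The solutions $Z(s,y;t,x)$ of $\partial_tZ=\frac12\partial_x^2Z+Z\dot W$,
started from $\delta_y$ at time $s$, have a positive and jointly continuous
version with the following properties.
\begin{enumerate}
\item[\rm(a)] Almost surely, the Chapman--Kolmogorov equations hold for all
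arguments. For all $(s,y;t,x)$ there is a measure on continuous paths from
$(s,y)$ to $(t,x)$ whose finite-dimensional densities are the corresponding
products of the kernels $Z$.
\item[\rm(b)] The law of $Z$ is invariant under space-time translations, under
time reversal, and under the shears
\[
 Z^\alpha(s,y;t,x):=\e^{\alpha(x-y)+\alpha^2(t-s)/2}\,Z(s,y+\alpha s;t,x+\alpha t).
\]
\item[\rm(c)] Put $\bar Z:=Z(s,y;t,x)/p_{t-s}(x-y)$. For every $n$ there is
$k<\infty$ such that
\[
 \Xi_n:=\sup_{0\le s<t\le n}\ \sup_{x,y\in\R}
 \frac{\bar Z+1/\bar Z}{(2+|x|+|y|)^k}\in L^1(\P).
\]
\end{enumerate}
\end{theorem}

Put $G:=\e^{(t-s)/24}Z$ and $\Gamma:=\e^{r(t-s)}Z$, and define $G^\alpha$ from
$Z^\alpha$ in the same way. We write
$\Gamma_{s,t}\phi(x):=\int\phi(y)\Gamma(s,y;t,x)\,\d y$, and similarly for $G$.
Thus $\Gamma_{0,t}\phi$ solves the linearization of \eqref{heat}. When
$r>1/24$,
\begin{equation}\label{shear}
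 \Gamma(s,y+\alpha s;t,x+\alpha t)
 =\e^{(v^2-\alpha^2)(t-s)/2-\alpha(x-y)}\,G^\alpha(s,y;t,x).
\end{equation}

The \emph{weight} of a set of paths is $\e^{(t-s)/24}$ times its measure in
(a). Its expectation is $\e^{(t-s)/24}p_{t-s}(x-y)$ times the probability of
that set for a Brownian bridge. Let $D(s,y;t,x)$ be the weight of the paths
that stay in $\R_+$. It is the decreasing limit of the kernels obtained by
imposing that constraint at finitely many dyadic times. By dominated
convergence, $D$ has the chaos expansion of $G$ with $p$ replaced by
\[
 d_t(y,x):=p_t(x-y)\big(1-\e^{-2xy/t}\big)\qquad(x,y>0).
\]
So $\e^{-(t-s)/24}D$ is the Green function of the Dirichlet problem on $\R_+$.
For measures $\phi$ and $\psi$ we write
\[
 D_{s,t}(\phi,\psi):=\iint D(s,y;t,x)\,\phi(\d y)\,\psi(\d x),
 \qquad D_t:=D_{0,t},
\]
and we define $G_t(\phi,\psi)$ likewise. In this notation a function stands for
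the measure with that density, and a set stands for its indicator.

\begin{theorem}[Known results for the linear equation]\label{th:exact}
Let $B$ be a standard Brownian motion that is independent of $\dot W$.
\begin{enumerate}
\item[\rm(a)] $\P\{\ln G(0,0;t,0)>at^{1/3}\}\le C\e^{-\kappa a}$ for all
$t\ge1$ and $a\ge0$.
\item[\rm(b)] Let $\phi(y)=\e^{B(y)-y}$. As $x\downarrow0$, the variable
$Y_t(x):=x^{-1}D_t(\phi,\delta_x)$ has a limit $Y_t$ in law, and
$b_t^{-1}\ln Y_t\Rightarrow\chi_4$ as $t\to\infty$.
\item[\rm(c)] The same holds for $\phi=\1_{\R_+}$, with limit $\chi_2$.
\item[\rm(d)] $b_t^{-1}\ln G_t(\R,\delta_0)\Rightarrow2^{-2/3}\chi_1$ as
$t\to\infty$.
\end{enumerate}
\end{theorem}

Part (a) is a weak form of a bound of Corwin and Ghosal \cite{CG}. For (d), see
\cite{QS,Virag,Wu}.

For (b), Parekh \cite{Parekh} proved that $Y_t$ has the law of $\e^{t/24}$
times the value at the origin of the half-line solution with Robin parameter
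$1/2$ and delta initial data. Imamura, Mucciconi and Sasamoto \cite{IMS} proved
the GSE limit of the latter for every Robin parameter above $-1/2$. The GSE law
at a hard wall had been predicted in \cite{GLD}.

Part (c) follows from \cite{ACQ} and the fact that here $Y_t$ is a copy of
$2G(0,0;t,0)$; see \cite{BLD}. This is the continuum form of an identity of
Barraquand and Wang \cite{BW}. With all parameters equal, their identity says
that in an i.i.d.\ inverse-gamma environment two families of simple-walk paths
of length $2n-1$ from $0$ have equally distributed partition functions: the
nonnegative paths, and the paths that end at $1$. The intermediate disorder
limits of the two sides are established in \cite{Parekh} and \cite{AKQ2}. We
use (c) only in case (ii), and (d) only in case (iii).

\section{The linear equation next to a wall}

This section proves two facts about the linear equation. The first is a rough
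bound that holds at all points simultaneously.

\begin{proposition}\label{pr:kernel}
Let $L:=T^{0.34}$. W.h.p.\ as $T\to\infty$, for all $0\le s<t\le T$ and
$x,y\in\R$,
\[
 G(s,y;t,x)\le\exp\Big\{L+\frac LT\big(|x|\wedge|y|\big)\Big\}\,p_{8(t-s)}(x-y).
\]
\end{proposition}

The second says that the limit laws are unchanged when the endpoints move by
somewhat more than $t^{1/3}$. Put
\[
 I:=[1,2],\qquad J_t:=[0,3t^{0.35}],\qquad H_t:=D_t(I,I).
\]
For an interval $A$, let $Q_t(A)$ denote $D_t(A,A)$ in case (i), $D_t(\R_+,A)$
in case (ii), and $G_t(\R,A)$ in case (iii).

\begin{proposition}\label{pr:limit}
In each of the three cases, both $b_t^{-1}\ln Q_t(I)$ and
$b_t^{-1}\ln Q_t(J_t)$ converge in law to $\chi$. In particular,
$b_t^{-1}\ln H_t\Rightarrow\chi_4$.
\end{proposition}

\subsection{Proof of Proposition \ref{pr:kernel}}

Apply Theorem \ref{th:green}(c) and Markov's inequality to the $O(T)$ time
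windows $[j,j+5]$. We obtain a constant $k$ such that, w.h.p.,
\begin{equation}\label{short}
 (T+|x|+|y|)^{-k}\le\frac{G(s,y;t,x)}{p_{t-s}(x-y)}\le(T+|x|+|y|)^k
\end{equation}
whenever $-3\le s<t\le T+3$ and $t-s\le4$. Next, $G(m,i;n,j)$ is a copy of
$\e^{-(i-j)^2/(2(n-m))}G(0,0;n-m,0)$. Theorem \ref{th:exact}(a) and a union
bound show that, w.h.p.,
\begin{equation}\label{lattice}
 G(m,i;n,j)\le(T+|i|+|j|)^{CT^{1/3}}\,\e^{-(i-j)^2/(2(n-m))}
\end{equation}
for all integers $i,j$ and all integers $-3\le m<n\le T+3$.

Suppose $t-s>4$. Put $m:=\lceil s\rceil+1$, $n:=\lfloor t\rfloor-1$,
$i:=\lfloor y\rfloor$ and $j:=\lfloor x\rfloor$. Since $1\le m-s\le2$, we have
$p_{m-s}(z-y)\le C\e^{-\kappa(z-y)^2}p_3(z-i)$. Hence \eqref{short} gives
\[
 G(s,y;m,z)\le C(T+|y|)^{2k}\,G(m-3,i;m,z)\qquad\text{for all }z\in\R.
\]
In the same way $G(n,z;t,x)\le C(T+|x|)^{2k}G(n,z;n+3,j)$. By the
Chapman--Kolmogorov equations,
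\[
 G(s,y;t,x)\le C(T+|x|+|y|)^{4k}\,G(m-3,i;n+3,j).
\]
Now $n-m+6\le2(t-s)$ and $(i-j)^2\ge\frac12(x-y)^2-1$. So \eqref{lattice}
yields
\[
 G(s,y;t,x)\le(T+|x|+|y|)^{CT^{1/3}}\,p_{4(t-s)}(x-y).
\]
By \eqref{short} this holds also when $t-s\le4$. The logarithm of the prefactor
is at most
\[
 CT^{1/3}\ln T+2CT^{-2/3}(|x|\wedge|y|)+CT^{-2/3}|x-y|,
\]
and the last term is at most $(x-y)^2/(16(t-s))+4C^2T^{-1/3}$. The proposition
follows. \qed

\subsection{Moving an endpoint}

\begin{lemma}\label{lem:step}
Let $\delta\in(0,1]$. Let $\phi$ and $\psi$ be finite random measures on
$[1,\infty)$ and $(0,\infty)$ respectively, jointly independent of the noise in
$(s,s+\delta)$. Suppose $|x-y|\le2$ for $\phi\otimes\psi$-almost all $(y,x)$.
Then for every $\nu\ge2$,
\[
 \P\Big\{D_{s,s+\delta}(\phi,\psi)<\e^{-4/\delta}\,\phi(\R)\int(x\wedge1)\,\psi(\d x)\Big\}
 \le C_\nu\,\delta^{\nu/4}.
\]
\end{lemma}

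\begin{proof}
Take $s=0$, fix $x,y>0$, and write $D=D(0,y;\delta,x)$. The $n$th chaos kernel
of $D/\E D$ is the joint density, at times $s_1<\dots<s_n$, of a
three-dimensional Bessel bridge from $y$ to $x$. That bridge is a mixture of
moduli of Brownian bridges in $\R^3$. The modulus of a Gaussian vector in
$\R^3$ with identity covariance and mean of length $a$ has density
\[
 \frac za\big(1-\e^{-2az}\big)p_1(z-a)\le\min\Big\{\frac za,\,2z^2\Big\}\,p_1(z-a)\le C,
\]
uniformly in $a$ and $z$. By scaling and the Markov property, the joint density
is at most $C^n\delta^{1/2}\prod_{i=0}^n(s_{i+1}-s_i)^{-1/2}$, where $s_0=0$
and $s_{n+1}=\delta$. The same expression bounds the spatial integral of its
square. Integrating over the times, we find that the $n$th chaos has variance
at most $C^n\delta^{n/2}/\sqrt{n!}$. Gaussian hypercontractivity then gives
\[
 \|D/\E D-1\|_\nu\le C_\nu\,\delta^{1/4},
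\]
uniformly in $x,y>0$.

Condition on $(\phi,\psi)$. By the inequalities of Minkowski and Chebyshev,
$D_\delta(\phi,\psi)$ is at least half of its conditional mean, outside an
event of probability $C_\nu\delta^{\nu/4}$. Finally,
$\frac12d_\delta(y,x)\ge\e^{-4/\delta}(x\wedge1)$ when $y\ge1$ and
$|x-y|\le2$.
\end{proof}

\begin{lemma}\label{lem:move}
The following hold as $t\to\infty$, with error probabilities that are uniform
over nonrandom finite measures $\phi$ on $1+J_t$.
\begin{enumerate}
\item[\rm(a)] W.h.p., $D_{t^{0.34}}(\phi,I)\ge\exp(-t^{0.37})\,\phi(\R)$.
\item[\rm(b)] Suppose that $\ln H_t\ge-t^{0.4}$ w.h.p. Then, w.h.p.,
$D_{\sqrt t}(\phi,I)\ge\exp(-t^{1/4})\,\phi(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n:=\lceil3t^{0.35}\rceil$, $\delta:=t^{0.34}/n\asymp t^{-0.01}$ and
$I_j:=[j,j+1]$. Choose $j\in\{1,\dots,n\}$ with $\phi(I_j)\ge\phi(\R)/n$.

For (a), apply Lemma \ref{lem:step} $n$ times, starting from $I_j$ and passing
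each time from $I_i$ to $I_{(i-1)\vee1}$. We lose the factor
$n^{-1}\e^{-4n/\delta}=\exp(-O(t^{0.36}))$. The probability of a failure is at
most $C_\nu n\delta^{\nu/4}$, which tends to zero if $\nu$ is large.

For (b), put $S:=\sqrt t-\delta$. In $D_{\delta,\sqrt t}(I_j,I)$ keep only the
paths that stay to the right of the segment from $(\delta,j-1)$ to
$(\sqrt t,0)$. This segment has slope $\alpha=-(j-1)/S$. By Theorem
\ref{th:green}(b),
\[
 D_{\delta,\sqrt t}(I_j,I)\ge\e^{-|\alpha|-\alpha^2S/2}\,H',
\]
where $H'$ is a copy of $H_S$. The right side is at least $\exp(-Ct^{0.2})$
w.h.p. Now apply Lemma \ref{lem:step} on $(0,\delta)$, to the restriction of
$\phi$ to $I_j$ and to $\psi(x)=\1_{I_j}(x)D_{\delta,\sqrt t}(\delta_x,I)$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:limit}}

Recall that $\chi$ has a continuous distribution function. Fix $a\in\R$, and
put $K:=t^{0.35}$.

\medskip\noindent\emph{Step 1:
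$\limsup_{t\to\infty}\P\{\ln Q_t(I)>ab_t\}\le\P\{\chi>a\}$.}

Let $\delta:=t^{-0.01}$ and $x\in(0,1]$. In case (i), let
$\phi(y)=\e^{B(y)-y}$, and apply Lemma \ref{lem:step} first on $(-\delta,0)$
and then on $(t,t+\delta)$. With an error probability that tends to zero
uniformly in $x$,
\[
 x^{-1}D_{-\delta,t+\delta}(\phi,\delta_x)\ge\e^{-8/\delta}\,\phi(I)\,Q_t(I).
\]
The left side is a copy of $Y_{t+2\delta}(x)$. Let $x\downarrow0$, and use
Theorem \ref{th:exact}(b). In case (ii) only the step on $(t,t+\delta)$ is
needed. In case (iii) we use that step with $x=1$, together with $G\ge D$.

\medskip\noindent\emph{Step 2:
$\liminf_{t\to\infty}\P\{\ln Q_t(J_t)>ab_t\}\ge\P\{\chi>a\}$.}

For $x\in(0,1]$ we have $x^{-1}d_1(z,x)\le C\e^{-z}$. Also,
$\sup_{y\ge0}(B(y)-y/2)<\infty$ a.s. Let $\phi_0(y):=\e^{-y/2}$ in case (i) and
$\phi_0:=1$ in case (ii). Markov's inequality, conditionally on $B$ and
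$\mathcal F_t$, shows that
\[
 Y_{t+1}(x)\le t\int_0^\infty\!\!\int_0^\infty\phi_0(y)\,D(0,y;t,z)\,\e^{-z}\,\d y\,\d z,
\]
with an error probability that tends to zero uniformly in $x$. By Proposition
\ref{pr:kernel}, w.h.p.\ the region $z>3K$ contributes at most $\e^{-K}$ to the
integral. In case (i) the same is true of the region $y>3K$. Thus
$Y_{t+1}(x)\le t\,(Q_t(J_t)+2\e^{-K})$ w.h.p. We let $x\downarrow0$ and use
Theorem \ref{th:exact}, noting that $K/b_t\to\infty$. In case (iii) the same
argument applies to $G_{t+1}(\R,\delta_{3K/2})$, because
$p_1(z)\le C\e^{-|z|}$.

\medskip\noindent\emph{Step 3: Comparison of the two quantities.}

Translate by one unit, and then move the wall back to the origin. This shows
that $Q_t(J_t)$ is stochastically at most $Q_t(1+J_t)$.

In case (i), attach a time interval of length $t^{0.34}$ to each end of
$[0,t]$. Apply Lemma \ref{lem:move}(a) to these two intervals in turn, with
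time reversed for the first one. This is allowed because in each application
the measure $\phi$ is independent of the noise in the attached interval. W.h.p.,
\[
 D_{-t^{0.34},\,t+t^{0.34}}(I,I)\ge\exp(-2t^{0.37})\,Q_t(1+J_t).
\]
Together with Step 2 this proves that $\ln H_t\ge-t^{0.4}$ w.h.p. Hence Lemma
\ref{lem:move}(b) is available, in all three cases.

Repeat the argument with Lemma \ref{lem:move}(b), at both ends in case (i) and
at the final end in the other cases. With $t':=t+2\sqrt t$ or $t':=t+\sqrt t$
respectively, we get
\[
 \P\{\ln Q_t(J_t)>ab_t\}\le\P\{\ln Q_{t'}(I)>ab_t-2t^{1/4}\}+o(1).
\]
Since $b_{t'}/b_t\to1$, the bound of Step 1 holds also for $Q_t(J_t)$, and the
bound of Step 2 holds also for $Q_t(I)$. \qed

\section{Proof of Theorem \ref{th:main}: upper bound}

In this section and the next, $T\to\infty$ and
\[
 L:=T^{0.34},\qquad K:=T^{0.35},\qquad y_T:=ab_T/\gamma,
\]
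where $a\in\R$ is fixed. Note that $b_T\ll L\ll K$. The main step is to bound
the mass ahead of the front.

\begin{proposition}\label{pr:UB}
If $r>1/24$, then
\[
 \liminf_{T\to\infty}\P\Big\{\int_{cT+y_T}^\infty u_T(x)\,\d x\le\frac1T\Big\}
 \ge\P\{\chi\le a\}.
\]
\end{proposition}

We first collect two tools.

\subsection{Weighted estimates and a projection}

For $\phi\in\mathcal D$, let $u^\phi$ be the solution of \eqref{heat} with
initial function $\phi$. The next proof uses a stochastic Young inequality as
in \cite{CK}, with the weight $P_t\phi$ that appears in the moment bounds of
\cite{CD}.

\begin{lemma}\label{lem:young}
Fix $n\ge1$ and $\nu>4$. There is a constant $C$ such that the following hold
for all $t\in(0,n]$, $x\in\R$, $\phi\in\mathcal D$ and unit intervals $A$.
\begin{enumerate}
\item[\rm(a)] $\|u_t^\phi(x)\|_\nu\le CP_t\phi(x)$ and
$\|\sup_Au_t^\phi\|_\nu\le C\sup_AP_{2t}\phi$.
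\item[\rm(b)] If $\phi\le\eta\le1$, then both bounds in {\rm(a)} hold for
$|u_t^\phi-\Gamma_{0,t}\phi|$, with $C\eta^\beta$ in place of $C$.
\item[\rm(c)] If $\phi\le\eta\le1$, then
$\|\sup_A|u_t^\phi-P_t\phi|\|_\nu\le C\eta\,t^{1/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\int\phi>0$. For $M\ge1$ and predictable fields $g$ and
$h$, put
\begin{gather*}
 \mathcal N(g):=\sup_{0<t\le n}\ \sup_{x\in\R}\ \e^{-Mt}\,\frac{\|g_t(x)\|_\nu}{P_t\phi(x)},\\
 X_t(x):=\int_{(0,t)\times\R}p_{t-s}(x-y)\big[g_s(y)\,\d s\,\d y+h_s(y)\,W(\d s\,\d y)\big].
\end{gather*}
As a function of $y$, the ratio $p_\tau(x-y)p_s(y-z)/p_{s+\tau}(x-z)$ is a
Gaussian density of variance $s\tau/(s+\tau)$. So by Minkowski's inequality,
\begin{equation}\label{bridge}
 \int p_\tau(x-y)^2\,(P_s\phi(y))^2\,\d y
 \le\big(s^{-1/2}+\tau^{-1/2}\big)\,(P_{s+\tau}\phi(x))^2.
\end{equation}
The Burkholder--Davis--Gundy inequality now gives
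\begin{equation}\label{young}
 \mathcal N(X)\le C_\nu M^{-1/4}\big[\mathcal N(g)+\mathcal N(h)\big].
\end{equation}
For fixed $M$, it also gives
$\|X_t(x)\|_\nu\le Ct^{1/4}[\mathcal N(g)+\mathcal N(h)]P_t\phi(x)$. To bound
increments, combine \eqref{bridge} with
\[
 |p_\tau(z)-p_\tau(z')|\le C\tau^{-1/8}|z-z'|^{1/4}\big[p_{2\tau}(z)+p_{2\tau}(z')\big].
\]
For $x,x'\in A$ this shows that $\|X_t(x)-X_t(x')\|_\nu$ is at most
$|x-x'|^{1/4}$ times the right side of \eqref{sup} below. Kolmogorov's
criterion then yields
\begin{equation}\label{sup}
 \Big\|\sup_A|X_t|\Big\|_\nu\le Ct^{1/8}\big[\mathcal N(g)+\mathcal N(h)\big]\sup_AP_{2t}\phi.
\end{equation}

For (a), the comparison principle lets us replace $f(z)$ by $rz$. If $M$ is
large, then \eqref{young} bounds the $\mathcal N$-norms of the Picard iterates
uniformly, and Fatou's lemma gives the first bound. The second follows from
\eqref{sup}.

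Now let $\phi\le\eta\le1$. There is $k\ge1+\beta$ such that
$|f(z)-rz|+|\sigma(z)-z|\le C(z^{1+\beta}+z^k)$ for all $z\ge0$. By (a), used
with higher moments, the fields $f(u^\phi)-ru^\phi$ and
$\sigma(u^\phi)-u^\phi$ have $\mathcal N$-norm at most $C\eta^\beta$. The
difference $X_t:=u_t^\phi-\Gamma_{0,t}\phi$ has the above form, with
\[
 g=rX+f(u^\phi)-ru^\phi,\qquad h=X+\sigma(u^\phi)-u^\phi.
\]
Moreover $\mathcal N(X)<\infty$, by the proof of (a). For large $M$,
\eqref{young} gives $\mathcal N(X)\le C\eta^\beta$, and \eqref{sup} completes
the proof of (b). Part (c) is \eqref{sup} with $g=f(u^\phi)$ and
$h=\sigma(u^\phi)$.
\end{proof}

When $\sigma$ is nonlinear, $u$ need not lie below the solution of the
linearized equation. A conditional expectation of $u$ does. The proof uses the
projection of stochastic integrals that is familiar from nonlinear filtering.

\begin{lemma}\label{lem:proj}
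On an extension of the probability space there is a white noise $\widetilde W$
with the following property. Let $\bar u_t(x):=\E[u_t(x)\mid\widetilde W]$, and
let $\widetilde\Gamma$ be the kernel $\Gamma$ built from $\widetilde W$. Then
for all $0\le s<t$ and $x\in\R$,
\[
 \bar u_t(x)\le\widetilde\Gamma_{s,t}\bar u_s(x)\quad\text{a.s.},
 \qquad\text{and}\qquad\E\bar u_t(x)=\E u_t(x)\le C(1+t).
\]
\end{lemma}

\begin{proof}
Taking expectations in the mild equation gives
$\E u_t(x)\le\sup u_0+t\sup f$.

Let $W^*$ be an independent white noise. Put $h:=u/\sigma(u)\in(0,1]$, with
$h:=1$ where $u=0$, and define
\[
 \d\widetilde W:=h\,\d W+\sqrt{1-h^2}\,\d W^*,\qquad
 \d W':=\sqrt{1-h^2}\,\d W-h\,\d W^*.
\]
By L\'evy's characterization, these are independent white noises in the joint
filtration of $W$ and $W^*$. In particular $\bar u$ is adapted to
$\widetilde W$. Also,
\[
 \sigma(u)\,\d W=u\,\d\widetilde W+\sigma(u)\sqrt{1-h^2}\,\d W'.
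\]
Every centered square-integrable functional of $\widetilde W$ is the
$\widetilde W$-integral of a field that is predictable for $\widetilde W$.
Testing against such integrals shows that, given $\widetilde W$, the
conditional expectation of $\int X\,\d W'$ is zero, and that of
$\int X\,\d\widetilde W$ is $\int\E[X\mid\widetilde W]\,\d\widetilde W$. Hence
$\bar u$ is a mild solution of
\[
 \partial_t\bar u=\tfrac12\partial_x^2\bar u+r\bar u-g+\bar u\,\dot{\widetilde W},
 \qquad g:=\E[ru-f(u)\mid\widetilde W]\ge0.
\]
By the stochastic Fubini theorem, the field
$\widetilde\Gamma_{s,t}\bar u_s-\int_s^t\widetilde\Gamma_{\tau,t}g_\tau\,\d\tau$
solves the same linear equation after time $s$, with the same initial value.
Both fields have bounded second moments on bounded time intervals, so they
agree.
\end{proof}

\subsection{Proof of Proposition \ref{pr:UB}}

In this proof $G$ denotes the kernel $G^\gamma$ built from $\widetilde W$. Put
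\[
 U_t(x):=\e^{\gamma(x-(c-\gamma)t)}\,\bar u_t(x+\gamma t).
\]
Since $(v^2-\gamma^2)/2=\gamma(c-\gamma)$, Lemma \ref{lem:proj} and
\eqref{shear} give $U_t\le G_{s,t}U_s$. The function $U_0$ is bounded. So by
Proposition \ref{pr:kernel}, w.h.p.,
\begin{equation}\label{far}
 \int_K^\infty\bar u_T(cT+x)\,\d x
 \le C\int_K^\infty\e^{-\gamma x+CL+Lx/T}\,\d x\le\e^{-\kappa K}.
\end{equation}
We claim that there is a copy $Q$ of $Q_T(J_T)$ such that, w.h.p.,
\begin{equation}\label{near}
 \int_{-K}^K\e^{\gamma x}\,\bar u_T(cT+x)\,\d x
 =\int_{-K}^KU_T(x+(c-\gamma)T)\,\d x\le CQ+\e^{-\kappa K}.
\end{equation}
In case (iii) this follows at once from $U_T\le CG_{0,T}1$.

Consider cases (i) and (ii), where $c=\gamma=v$. Divide $[0,T]$ into
$n:=\lceil T^3\rceil$ equal parts by times $0=s_0<\dots<s_n=T$. Let
$V_0:=U_0$ and $V_{j+1}:=G_{s_j,s_{j+1}}(V_j\1_{[-K,\infty)})$. Split
$U_{s_j}$ at $-K$ for each $j$. By induction,
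\begin{equation}\label{split}
 U_T\le V_n+\sum_{j<n}G_{s_j,T}\big(U_{s_j}\1_{(-\infty,-K)}\big)\qquad\text{a.e.}
\end{equation}
By Proposition \ref{pr:kernel}, w.h.p.\ the integral of the sum is at most
\[
 \sum_{j<n}\int_{-\infty}^{-K}\e^{vy+L+L|y|/T}\,\bar u_{s_j}(y+vs_j)\,\d y.
\]
By Lemma \ref{lem:proj}, this has expectation at most $CT^4\e^{2L-vK}$. So it
is at most $\e^{-vK/2}$ w.h.p. This is the point at which the saturation of $f$
produces a wall.

The integral $\int_{-K}^KV_n$ is the weight, integrated against $U_0$ at time
$0$ and over $[-K,K]$ at time $T$, of the paths that are at or above $-K$ at
every $s_j$. If such a path goes below $-K-1$, then it moves by one unit within
one interval of the partition. The expected contribution of these paths is at
most $CKn\exp(T/24-T^2/2)$. So w.h.p.\ they contribute at most $\e^{-T}$.

All the remaining paths stay in $[-K-1,\infty)$. In case (ii), translation by
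$K+1$ bounds their contribution by $C$ times a copy of $D_T(\R_+,J_T)$. In case
(i) we have $U_0(y)\le C\e^{-(\mu-v)y}$. By Proposition \ref{pr:kernel}, the
starting points $y>K$ then contribute at most $\e^{-\kappa K}$ w.h.p. The other
starting points contribute at most $C$ times a copy of $D_T(J_T,J_T)$. This
proves \eqref{near}.

Since $|y_T|\le K$ for large $T$, \eqref{far} and \eqref{near} show that,
w.h.p.,
\[
 \E\Big[\int_{cT+y_T}^\infty u_T(x)\,\d x\ \Big|\ \widetilde W\Big]
 \le C\e^{-ab_T}Q+\e^{-\kappa K}.
\]
By Proposition \ref{pr:limit}, the probability that the right side is at most
$T^{-2}$ tends to $\P\{\chi\le a\}$. The conditional Markov inequality finishes
the proof. \qed

\begin{proof}[Proof of the upper bound in Theorem \ref{th:main}]
Use the Markov property at time $T$, and sum the second bound of Lemma
\ref{lem:young}(a) over unit intervals. For every $x_*\in[-\infty,\infty)$,
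\begin{equation}\label{masssup}
 \E\Big[\sup_{x\ge x_*}u_{T+1}(x)\ \Big|\ \mathcal F_T\Big]
 \le C\int\e^{-(x_*-z)_+}\,u_T(z)\,\d z.
\end{equation}
Let $r>1/24$, and take $x_*:=cT+y_T+T^{1/4}$. The part of the integral with
$z<cT+y_T$ has expectation at most $CT\exp(-T^{1/4})$. Proposition
\ref{pr:UB} handles the other part. Therefore
$\liminf\P\{R_{T+1}\le x_*\}\ge\P\{\chi\le a\}$. As $a$ is arbitrary,
\begin{equation}\label{UB}
 \limsup_{T\to\infty}\P\{\gamma(R_T-cT)>ab_T\}\le\P\{\chi>a\}.
\end{equation}

If $r<1/24$, then Lemma \ref{lem:proj} and Proposition \ref{pr:kernel} give,
w.h.p.,
\[
 \int\bar u_T(x)\,\d x\le\e^{(r-1/24)T}\int u_0(y)\,\e^{L+L|y|/T}\,\d y,
\]
and the right side tends to zero. So $\int u_T\to0$ in probability. Now
\eqref{masssup} with $x_*=-\infty$ proves the first assertion of the theorem.
\end{proof}

\section{Proof of Theorem \ref{th:main}: lower bound}

From now on $r>1/24$. We measure the size of the solution near a point by
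\[
 \ell(t,x):=\ln\int_{x+I}\big(u_t(z)\wedge1\big)\,\d z.
\]
The lower bound follows from two propositions. The first brings a small amount
of mass to the right place. The second lets it grow to the level $\theta$.

\begin{proposition}\label{pr:LB}
Let $T':=\lfloor T-T^{0.3}\rfloor$. Then
\[
 \liminf_{T\to\infty}\P\big\{\ell(T',cT'+y_T)\ge-2T^{1/4}\big\}\ge\P\{\chi>a\}.
\]
\end{proposition}

\begin{proposition}\label{pr:grow}
If $m,\tau\to\infty$ and $m=o(\tau)$, then uniformly in $s\ge0$ and $x\in\R$,
\[
 \P\{\ell(s,x)\ge-m,\ R_{s+\tau}<x\}\to0.
\]
\end{proposition}

\subsection{Linearization over long times}

Lemma \ref{lem:young}(b) holds on bounded time intervals, and its constant
grows exponentially with the length of the interval. The next lemma avoids this
loss by estimating relative errors, one unit of time after another.

\begin{lemma}\label{lem:lin}
Let $s\ge0$ and $\eta\in(0,1]$. Let $O_1,\dots,O_n\subset\R$ be Borel sets and
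$A$ a bounded interval. Let $w_0$ be an $\mathcal F_s$-measurable function with
$0\le w_0\le u_s$, and put $w_j:=\1_{O_j}\Gamma_{s+j-1,s+j}w_{j-1}$. Then
\[
 \P\Big\{\max_{0\le j\le n}\sup_xw_j(x)\le\eta,\ \
 \int_A(u_{s+n}\wedge1)<(1-\eta^{\beta/3})^n\int_Aw_n\Big\}\le Cn\,\eta^{\beta/3}.
\]
\end{lemma}

\begin{proof}
Write $\Gamma_j:=\Gamma_{s+j-1,s+j}$, and let $\mathcal S_j$ be the solution
map of \eqref{heat} over the same time interval. Put
\[
 \phi_0:=w_0,\qquad\phi_j:=\1_{O_j}\min\{\mathcal S_j\phi_{j-1},\ \Gamma_j\phi_{j-1}\}.
\]
Then $\phi_j\le w_j$, and $\phi_j\le u_{s+j}$ by the comparison principle. Let
$O_0:=\R$ and $\psi_n:=\1_{A\cap O_n}$, and define backwards
\[
 \psi_{j-1}(y):=\1_{O_{j-1}}(y)\int\Gamma(s+j-1,y;s+j,x)\,\psi_j(x)\,\d x.
\]
The numbers $\Phi_j:=\int\phi_j\psi_j$ satisfy $\Phi_0=\int_Aw_n$ and
$\Phi_n=\int_A\phi_n$. Moreover,
\[
 \Phi_{j-1}=\int(\Gamma_j\phi_{j-1})\,\psi_j,\qquad
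 0\le\Phi_{j-1}-\Phi_j\le\int|\mathcal S_j\phi_{j-1}-\Gamma_j\phi_{j-1}|\,\psi_j.
\]

The function $\phi_{j-1}$ depends on the noise before the $j$th time interval,
and $\psi_j$ on the noise after it. Condition on both, and write $\E'$ for the
conditional expectation. Suppose that $\phi_{j-1}\le\eta$, and put
$\Pi:=\int(P_1\phi_{j-1})\psi_j$. This is finite. If it is zero then
$\Phi_{j-1}=\Phi_j=0$, so suppose it is positive. Lemma \ref{lem:young}(b)
gives
\[
 \E'[\Phi_{j-1}-\Phi_j]\le C\eta^\beta\,\Pi.
\]
Next, $\e^{-r}\Phi_{j-1}/\Pi$ is an average of the variables
$\bar Z(s+j-1,y;s+j,x)$ with respect to a probability measure on $(y,x)$. By
Theorem \ref{th:green}, these variables have a common law and an integrable
reciprocal. Jensen's inequality gives $\E'[\Pi/\Phi_{j-1}]\le C$. Thus, outside
an event of conditional probability $C\eta^{\beta/3}$,
\[
 \Phi_{j-1}-\Phi_j\le\eta^{2\beta/3}\,\Pi\le\eta^{\beta/3}\,\Phi_{j-1}.
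\]
Take a union over $j$, and note that $\phi_n\le u_{s+n}\wedge1$ when
$w_n\le\eta$.
\end{proof}

We use this to carry mass along a straight line.

\begin{lemma}\label{lem:leg}
Let $s\ge0$, $x$, $m$, $\alpha$ and the integer $n\le T$ be nonrandom functions
of $T$. Suppose that $n\to\infty$, that $\alpha$ stays in a compact subset of
$(0,\infty)$, and that
\begin{equation}\label{legcond}
 m+\tfrac12(v^2-\alpha^2)_+\,n+n^{0.34}\le0.
\end{equation}
Then there is a copy $H$ of $H_{n-1}$ such that, w.h.p., $\ell(s,x)\ge m$
implies
\[
 \ell(s+n,x+\alpha n)\ge m+\tfrac12(v^2-\alpha^2)\,n+\ln H-2T^{1/5}.
\]
\end{lemma}

\begin{proof}
On the event $\{\ell(s,x)\ge m\}$, let $w_0$ be the multiple of
$(u_s\wedge1)\1_{x+I}$ that has integral $\exp(m-T^{1/5})$. Off that event let
$w_0:=0$. In either case $w_0\le\exp(-T^{1/5})$. Take
$O_j:=[x+\alpha j,\infty)$ in Lemma \ref{lem:lin}.

Let $G^\alpha$ be built from the noise with its origin moved to $(s,x)$, and
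let $D^\alpha$ be the corresponding killed kernel. By \eqref{shear}, for
$z\ge0$ and $1\le j\le n$,
\[
 w_j(x+\alpha j+z)\le\exp\big\{m-T^{1/5}+\tfrac12(v^2-\alpha^2)j+2\alpha\big\}
 \max_{y\in I}G^\alpha(0,y;j,z).
\]
By \eqref{legcond} and Proposition \ref{pr:kernel} with time horizon $n$,
w.h.p.\ all the $w_j$ are at most $\eta:=C\exp(-T^{1/5})$. Note that
$n\eta^{\beta/3}\to0$. On the other hand, on $\{\ell(s,x)\ge m\}$,
\[
 \int_{x+\alpha n+I}w_n\ge\exp\big\{m-T^{1/5}+\tfrac12(v^2-\alpha^2)n-\alpha\big\}
 \min_{y,z\in I}G^\alpha(0,y;1,z)\cdot D^\alpha_{1,n}(I,I).
\]
The minimum is a positive random variable with a fixed law. Put
$H:=D^\alpha_{1,n}(I,I)$ and apply Lemma \ref{lem:lin}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:LB}}

We first travel at a distance of order $K$ ahead of the front, where the
solution is very small. Then we fall back to the front during a short final
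period of length $S$. Put
\[
 S:=\big\lceil\sqrt T\,\big\rceil\ \text{ in cases (i) and (ii)},\qquad
 S:=\Big\lceil\frac{2K-y_T}{c-\gamma}\Big\rceil\ \text{ in case (iii)},
\]
and let $n:=T'-S$. Then $n/T\to1$.

\medskip\noindent\emph{Step 1.} We show that
\begin{equation}\label{ahead}
 \liminf_{T\to\infty}\P\{\ell(n,cn+2K)\ge-\gamma(2K-y_T)\}\ge\P\{\chi>a\}.
\end{equation}

In case (i), choose $x_0$ with $\ell(0,x_0)>-\infty$. Apply Lemma
\ref{lem:leg} from $(0,x_0)$, with duration $S$, $m=-T^{1/4}$ and
$\alpha=v+(2K-x_0)/S$. Here $\frac12(v^2-\alpha^2)S=-2vK+O(T^{1/5})$, and
$\ln H_{S-1}$ is of order $T^{1/6}$ in probability. So, w.h.p.,
\[
 \ell(S,vS+2K)\ge-2vK-2T^{1/4}.
\]
Apply the lemma again from this point, with duration $n-S$, $\alpha=v$ and
$m=-2vK-2T^{1/4}$. Condition \eqref{legcond} holds because $L\ll K$. W.h.p.,
\[
 \ell(n,vn+2K)\ge-2vK+\ln H-3T^{1/4},
\]
where $H$ is a copy of $H_{n-S-1}$. Proposition \ref{pr:limit} gives
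\eqref{ahead}.

In cases (ii) and (iii), use Lemma \ref{lem:lin} with $s=0$,
$w_0=u_0\1_{[K,\infty)}$ and $O_j=[cj+K,\infty)$. By \eqref{shear} and
Proposition \ref{pr:kernel} for $G^\gamma$, w.h.p.,
\[
 w_j(cj+z)\le C\e^{-\gamma z+CL+Lz/T}\le\e^{-\gamma K/2}\qquad(z\ge K,\ 0\le j\le n).
\]
For large $T$, the function $\e^{\gamma y}u_0(y)$ is bounded below on
$[K,\infty)$ by a positive constant. So Lemma \ref{lem:lin} and \eqref{shear}
give, w.h.p.,
\[
 \ell(n,cn+2K)\ge-2\gamma K+\ln V-C.
\]
Here $V$ is the $G^\gamma$-weight of the paths $X$ that satisfy
\begin{equation}\label{constraint}
 X_j\ge K+(c-\gamma)j\qquad\text{for }j=0,\dots,n-1,
\end{equation}
integrated over $X_0\in\R$ and $X_n\in(c-\gamma)n+2K+I$.

In case (ii), keep only the paths that stay in $[2K,\infty)$. This shows that
$V$ is at least a copy of $Q_n(I)$.

In case (iii), dropping \eqref{constraint} turns $V$ into a copy of $Q_n(I)$. A
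path that violates \eqref{constraint} at time $j=n-\tau$ has displacement
$h:=X_n-X_j\ge K+(c-\gamma)\tau$. For such $h$,
\[
 p_{8\tau}(h)\le\sqrt2\,p_{16\tau}(h)\,\e^{-(c-\gamma)h/32}.
\]
Apply Proposition \ref{pr:kernel} on $[0,j]$ and on $[j,n]$. Since $c>\gamma$,
w.h.p.\ the total weight of the violating paths is at most
\[
 \sum_{\tau=1}^n\e^{CL}\int_{K+(c-\gamma)\tau}^\infty\e^{Lh/T}\,p_{8\tau}(h)\,\d h
 \le\e^{-\kappa K}.
\]
In both cases, \eqref{ahead} now follows from Proposition \ref{pr:limit}.

\medskip\noindent\emph{Step 2.} Apply Lemma \ref{lem:leg} from $(n,cn+2K)$,
with duration $S$ and
\[
 m=-\gamma(2K-y_T)-T^{1/4},\qquad\alpha=c-\frac{2K-y_T}{S}.
\]
By the choice of $S$, we have $\alpha\to\gamma$ and
$(\alpha-\gamma)^2S=O(T^{1/5})$. The identity $\gamma c=(\gamma^2+v^2)/2$ gives
\[
 \tfrac12(v^2-\alpha^2)S=\gamma(2K-y_T)-\tfrac12(\alpha-\gamma)^2S.
\]
Since $S^{0.34}\ll T^{1/4}$, condition \eqref{legcond} holds. Also,
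$\ln H_{S-1}\ge-T^{1/5}$ w.h.p. The line ends at time $T'$ and position
$cT'+y_T$. So, w.h.p., the event in \eqref{ahead} implies that
$\ell(T',cT'+y_T)\ge-2T^{1/4}$. \qed

\subsection{Proof of Proposition \ref{pr:grow}}

\emph{Step 1: Small solutions grow on average.} Put
$\Lambda_{i,j}:=\ln\min_I\Gamma_{i,j}\1_I$ for integers $i<j$. This array is
superadditive, stationary and ergodic, and it is integrable by Theorem
\ref{th:green}(c). Moreover,
\[
 \Lambda_{0,j+1}\ge\tfrac12v^2j+\ln H_j+\ln\min_{y,z\in I}\Gamma(j,y;j+1,z).
\]
By Kingman's theorem and Proposition \ref{pr:limit},
$\lim_j\E\Lambda_{0,j}/j\ge v^2/2$. Fix $n$ with $\E\Lambda_{0,n}>0$.

For $\varepsilon\in(0,1]$ put
\[
 \zeta_\varepsilon:=\ln\Big(\varepsilon^{-1}\min_Iu_n^{\varepsilon\1_I}\Big).
\]
By Lemma \ref{lem:young}(b), $\zeta_\varepsilon\to\Lambda_{0,n}$ in probability
as $\varepsilon\downarrow0$. We bound the lower tail by the iteration argument
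of Mueller \cite{Mueller}. For $\delta\le1$ we have $P_\delta\1_I\ge1/3$ on
$I$. So by Lemma \ref{lem:young}(c) with $\nu=32$,
\[
 \P\Big\{\min_Iu_\delta^{\varepsilon\1_I}<\varepsilon/4\Big\}\le C\delta^4.
\]
Apply this $N$ times with $\delta=n/N$, using the Markov property and the
comparison principle. We get
$\P\{\zeta_\varepsilon<-N\ln4\}\le CN^{-3}$ for all $N\ge n$, uniformly in
$\varepsilon$.

Define a random variable $\xi$ by
$\P\{\xi<z\}=\sup_{\varepsilon\le\varepsilon_0}\P\{\zeta_\varepsilon<z\}$. It
is integrable, and it increases in law to $\Lambda_{0,n}$ as
$\varepsilon_0\downarrow0$. We fix $\varepsilon_0$ so small that $\E\xi>0$.

\medskip\noindent\emph{Step 2: Reaching a level of order one.} We claim that
for every $\delta>0$ there is $\varepsilon>0$ such that, for each fixed
$z\in\R$,
\begin{equation}\label{tight}
 \limsup\ \sup_{s,x}\ \P\Big\{\ell(s,x)\ge-m,\ \min_{x+z+I}u_{s+\tau}<\varepsilon\Big\}\le\delta.
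\end{equation}
Write $\tau=t_0+Nn$ with $t_0\in[1,n+1)$ and $N$ an integer, and put
\[
 h_j:=\ln\min_{x+z+I}u_{s+t_0+jn}.
\]
Condition on $\mathcal F_s$, on the event $\{\ell(s,x)\ge-m\}$. Let $\phi$ be
the multiple of $(u_s\wedge1)\1_{x+I}$ with integral $\e^{-2m}$. Then
$\phi\le u_s\wedge\e^{-m}$. By Lemma \ref{lem:young}(b), the solution started
from $\phi$ at time $s$ differs from $\Gamma_{s,s+t_0}\phi$, at time $s+t_0$
and uniformly on $x+z+I$, by $o(\e^{-2m})$ in probability. By Theorem
\ref{th:green}(c), on that interval
$\Gamma_{s,s+t_0}\phi\ge\e^{-2m}/(C_z\Xi)$, where $\Xi$ is a copy of
$\Xi_{n+1}$. Hence $h_0\ge-3m$ w.h.p.

By Step 1 and the comparison principle, given the past,
$h_{j+1}-(h_j\wedge\ln\varepsilon_0)$ stochastically dominates $\xi$. Let
$\xi_1,\xi_2,\dots$ be independent copies of $\xi$. By induction, when
$h_0\ge-3m$ the variable $h_N$ stochastically dominates
\[
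 \min\Big\{-3m+\sum_{j=1}^N\xi_j,\ \ \ln\varepsilon_0+\min_{1\le i\le N}\sum_{j=i}^N\xi_j\Big\}.
\]
The first entry tends to $+\infty$ in probability, since $m=o(N)$. The second
stochastically dominates
$\ln\varepsilon_0+\inf_{i\ge1}(\xi_1+\dots+\xi_i)$, which is a.s.\ finite and
does not depend on $z$. This proves \eqref{tight}.

\medskip\noindent\emph{Step 3: Reaching the level $\theta$.} Fix $\delta$, and
take $\varepsilon$ from \eqref{tight}. There are $t_1>0$ and $z_1\in\R$ such
that the event $E:=\{u_{t_1}^{\varepsilon\1_I}(z_1)\ge\theta\}$ has positive
probability.

Indeed, otherwise $w:=u^{\varepsilon\1_I}$ is a.s.\ at most $\theta$ at all
positive times, and so $f(w)\ge-Cw$. Add the drift $M\1_{[0,1]\times[0,3]}$ to
the noise by an equivalent change of measure. Since $\sigma(w)\ge w$, the mean
of $w$ under the new measure is a bounded mild supersolution of
\[
 \partial_tg=\tfrac12\partial_x^2g+(M\1_{[0,3]}-C)g\qquad(0<t\le1).
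\]
By the Feynman--Kac formula, this mean is at least $\kappa\varepsilon\e^{M-C}$
at $(1,3/2)$. For large $M$ this exceeds $\theta$, a contradiction.

Choose an integer $k$ with $(1-\P(E))^k<\delta/2$. Consider the $2k$ sites
$x+id$, $1\le i\le2k$, and let $E_i$ be the event $E$ for the noise with its
origin moved to $(s+\tau-t_1,\,x+id)$. The event $E$ can be approximated by
events that depend on the noise in a bounded set. We may therefore fix
$d>|z_1|$ so large that, for any $k$ of the sites, the probability that none of
their events $E_i$ occurs is at most $\delta$.

Call the $i$th site good if $u_{s+\tau-t_1}\ge\varepsilon$ on $x+id+I$. By
\eqref{tight} and Markov's inequality, the probability that $\ell(s,x)\ge-m$
and fewer than $k$ sites are good is at most $2\delta+o(1)$. The events $E_i$
are independent of the set of good sites. If $E_i$ occurs at a good site, then
the comparison principle gives $R_{s+\tau}\ge x+id+z_1\ge x$. So the
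probability in the proposition is at most $3\delta+o(1)$. \qed

\begin{proof}[Proof of the lower bound in Theorem \ref{th:main}]
Apply Proposition \ref{pr:grow} with $s=T'$, $x=cT'+y_T$, $m=2T^{1/4}$ and
$\tau=T-T'\sim T^{0.3}$. Together with Proposition \ref{pr:LB}, it gives
\[
 \liminf_{T\to\infty}\P\{R_T\ge cT'+y_T\}\ge\P\{\chi>a\}.
\]
Since $T-T'=o(b_T)$ and $a$ is arbitrary,
\[
 \liminf_{T\to\infty}\P\{\gamma(R_T-cT)>ab_T\}\ge\P\{\chi>a\}.
\]
This and \eqref{UB} prove the theorem.
\end{proof}

\end{document}
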